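\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\D{\mathbb D}
\def\C{\mathbb C}
\def\S{\mathbb S}
\def\I{\mathcal I}
\def\m{\mathbf m}
\def\e{\varepsilon}
\def\Sp{{\rm Sp}}
\def\Tr{{\rm Tr}}

\begin{document}

\title[Ellipses and the Steklov spectrum]{Nearly circular ellipses are determined by their Steklov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ellipse of sufficiently small eccentricity is determined, up to congruence, by its Steklov spectrum among all bounded planar domains with smooth boundary. The competing domain is not assumed to be symmetric, convex, analytic or close to a disk. The result follows from a uniqueness theorem for nearly circular analytic domains with one or two axes of symmetry. For two axes, the hypothesis of that theorem holds on an open dense set of shapes. The proof expresses the Steklov eigenvalues through the Grunsky coefficients of the conformal welding defined by arc length.
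\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C$ be a bounded domain with $C^\infty$ boundary. Its {\it Dirichlet-to-Neumann operator} $\Lambda_\Omega$ sends a function on $\partial\Omega$ to the outward normal derivative of its harmonic extension. The eigenvalues of $\Lambda_\Omega$, listed with multiplicities, form the {\it Steklov spectrum}
$$
\Sp(\Omega)=\{0=\lambda_0<\lambda_1\le\lambda_2\le\dots\}.
$$
The eigenvalues of the unit disk $\D$ are $\lambda_k^0=\lceil k/2\rceil$. We call $\Omega$ {\it spectrally determined} if every bounded planar domain with smooth boundary and the same Steklov spectrum is congruent to $\Omega$.

For simply connected domains, the inverse problem amounts to recovering a positive function $a$ on the unit circle $\S$ from the spectrum of $a\Lambda_\D$, up to conformal equivalence \cite{JS1}. Jollivet and Sharafutdinov \cite{JS2} used zeta-invariants to prove that isospectral families of such domains are $C^\infty$-compact. Jin and Wang \cite{JW1,JW2} extended this to all smooth planar domains. Compactness cannot be improved to uniqueness in general: Hu, Shi and Tang \cite{HST} have found non-congruent isospectral domains that are analytic, strictly convex and arbitrarily close to a disk. The question is therefore which domains are spectrally determined.

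Disks are spectrally determined \cite{We,E,GPPS}, and so are concentric annuli \cite{JW1}. There are also inverse results within classes of polygons \cite{KLPPS,DGMRV}. We know of no earlier result that decides the question for a non-circular ellipse. Our main result does so near the disk.

\begin{theorem}\label{T1}
There exists $e_0>0$ such that every ellipse of eccentricity less than $e_0$ is spectrally determined.
\end{theorem}

The corresponding theorem for the Laplacian is due to Hezari and Zelditch \cite{HZ}, who extract billiard dynamics from the wave trace. That approach is not available here, because
\begin{equation}\label{asym}
\lambda_k=\lambda_k^0+O(k^{-\infty})
\end{equation}
for every smooth simply connected domain of perimeter $2\pi$ \cite{E}. The shape has to be read from the remainders in \eqref{asym}, which are exponentially small for an ellipse.

We derive Theorem \ref{T1} from a more general statement. Let $\Omega$ be smooth and simply connected, of perimeter $2\pi$, and let $z(s)$ be a positively oriented arc length parametrization of $\partial\Omega$. By the conformal welding theorem (see \cite{Ki} for the smooth case), there is a unique pair of conformal maps $f$ and $\psi$ with the following properties. The map $f$ takes $\Omega$ onto the interior of a smooth Jordan curve, $\psi$ takes $\{|\zeta|>1\}$ onto the exterior of that curve, both are diffeomorphisms up to the boundary, and
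\begin{equation}\label{weld}
f(z(s))=\psi(e^{is}),\qquad \psi(\zeta)=\zeta+\sum_{k\ge1}b_k\zeta^{-k}.
\end{equation}
We call $b_1,b_2,\dots$ the {\it welding coefficients} of $\Omega$. They determine $\Omega$ up to congruence, and they vanish for the disk.

For any sequence $\beta=(\beta_k)_{k\ge1}$, define $c_{mn}(\beta)$ by the identities of formal power series
\begin{equation}\label{gen}
X_\beta(x,y)=\sum_{i,j\ge1}\beta_{i+j-1}x^iy^j,\qquad
-\log(1-X_\beta)=\sum_{m,n\ge1}c_{mn}(\beta)x^my^n .
\end{equation}
Each $c_{mn}$ is a polynomial with non-negative coefficients. For example,
$$
c_{1n}=\beta_n,\qquad c_{22}=\beta_3+\tfrac12\beta_1^2,\qquad c_{33}=\beta_5+\beta_1\beta_3+\beta_2^2+\tfrac13\beta_1^3 .
$$

\begin{theorem}\label{T2}
For every $\alpha>1$ and $A\ge1$ there exists $r_0>0$ with the following property. Let the welding coefficients of $\Omega$ be $b_k=r^{k+1}\beta_k$, where $0<r<r_0$, the numbers $\beta_k$ are real, and $|\beta_k|\le Ak^{-\alpha}$. Assume that one of the following conditions holds:
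\begin{enumerate}
\item[(i)] $\beta_k=0$ for even $k$, and $|c_{nn}(\beta)-\beta_{2n-1}|\ge A^{-1}n^{-\alpha}$ for all $n\ge2$;
\item[(ii)] $\beta_k\ge A^{-1}k^{-\alpha}$ for all $k\ge1$.
\end{enumerate}
Then $\Omega$ is spectrally determined.
\end{theorem}

For small $r$, every such sequence $b$ comes from a strictly convex domain with analytic boundary (Lemma \ref{L21}). This domain has two axes of symmetry in case (i) and one in case (ii). We think of $\beta$ as the shape of the domain and of $r$ as its distance from the disk. The proof also allows simply connected multisheet competitors, so it gives uniqueness for the problem of recovering $a$.

Positivity as in (ii), with some $A$, is an open condition in the norm $\sup_k k^\alpha|\beta_k|$. Condition (i) is generic in the following sense.

\begin{proposition}\label{P3}
Let $\alpha>2$. Let $U$ be the set of real sequences $\beta$ that vanish at even indices and satisfy $\sum_k k|\beta_k|<1$ and $\sup_k k^\alpha|\beta_k|<\infty$. Give $U$ the topology of the latter norm. The sequences satisfying {\rm(i)} with some $A$ form an open dense subset of $U$, and on this subset $A$ can be chosen locally uniformly.
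\end{proposition}

Theorem \ref{T2} may be compared with Zelditch's theorems on the Laplace spectrum of analytic domains with one or two symmetries \cite{Z1,Z2}. In those theorems the competitor belongs to the same symmetric analytic class, whereas here it is an arbitrary smooth domain. The equality case of the Hersch--Payne--Schiffer inequality $\lambda_1\lambda_2\le1$ \cite{HPS} also singles out some non-circular domains. They have $\psi=\zeta+b_1/\zeta$ (see \eqref{prod} below), and nearly circular ellipses are not among them. We do not estimate $e_0$, and our method does not decide the case of large eccentricity.

The idea of the proof is as follows. To leading order in $r$, the mean of the pair $\lambda_{2n-1},\lambda_{2n}$ gives $|\beta_n|$ for $n\ge2$, and the gap in the pair gives $|c_{nn}(\beta)|$. The difference $c_{nn}-\beta_{2n-1}$ depends only on earlier coefficients. Once these are known, $\beta_{2n-1}$ lies on two known circles in $\C$. For real data the circles are tangent, so they have only one common point. Tangency is not stable under arbitrary perturbations. We therefore compare the exact equations to second order, uniformly in $n$, and show that the errors are small relative to the curvature terms.

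Several ingredients are borrowed. The relation between welding and the Grunsky operator is classical; see \cite{Po,TT}. Steklov eigenvalues were compared with conformal quantities in \cite{Di}, and the second variation of the Steklov zeta function at the disk was computed in \cite{JS3}. Our trial functions follow the idea of \cite{HPS}. The reduction of a pair of eigenvalues to a $2\times2$ problem is a standard device for Hill's equation \cite{KM}.

Section 2 rewrites the Steklov problem in terms of the Grunsky operator and bounds the welding coefficients of any domain by its eigenvalues. Section 3 gives equations for the eigenvalues of a nearly circular domain. Theorem \ref{T2} is proved in Section 4 and Theorem \ref{T1} in Section 5. The Appendix contains two proofs that are not needed for Theorem \ref{T1}.

\section{The Grunsky operator of a domain}

In Sections 2 and 3, all domains are smooth and simply connected (possibly multisheet) and have perimeter $2\pi$.

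\begin{lemma}\label{L21}
{\rm(a)} Replacing $z(s)$ by $z(s+\phi)$ multiplies $b_k$ by $e^{-i(k+1)\phi}$. Replacing $z(s)$ by $\overline{z(-s)}$, which parametrizes the reflected domain, conjugates $b_k$.

{\rm(b)} Domains with the same welding coefficients are congruent.

{\rm(c)} If $\rho$ is small enough and $|b_k|\le\rho^{k+1}$ for all $k$, then the $b_k$ are the welding coefficients of a strictly convex planar domain with analytic boundary.
\end{lemma}

\begin{proof}
Part (a) follows from the uniqueness of the pair \eqref{weld}. In (b), the biholomorphism $g=\tilde f^{-1}\circ f$ between the two domains preserves arc length on the boundary. The harmonic function $\log|g'|$ thus vanishes on the boundary, and $g$ is a rigid motion. Part (c) is proved in the Appendix.
\end{proof}

Since $(\psi(\zeta)-\psi(\omega))/(\zeta-\omega)=1-X_b(1/\zeta,1/\omega)$, the numbers $c_{mn}(b)$ are the Grunsky coefficients of $\psi$. We use two classical facts \cite[Chapters 3 and 9]{Po}. First, the Faber polynomials $F_m$ satisfy
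\begin{equation}\label{faber}
F_m(\psi(\zeta))=\zeta^m+m\sum_{n\ge1}c_{mn}(b)\zeta^{-n}.
\end{equation}
Second, the symmetric matrix $B_{mn}=\sqrt{mn}\,c_{mn}(b)$ has norm less than $1$ on $\ell^2$, because $\psi(\S)$ is a quasicircle.

We regard the complex space $\ell^2$ as a real Hilbert space and set
$$
K\xi=\overline{B\xi},\qquad (N\xi)_n=n\xi_n .
$$
The operator $K$ is self-adjoint, anticommutes with multiplication by $i$, and satisfies $\|K\|<1$.

\begin{lemma}\label{L22}
The numbers $\lambda_1,\lambda_2,\dots$ are the min-max values of the quotient
\begin{equation}\label{ray}
\frac{\|\xi\|^2-\|K\xi\|^2}{\|N^{-1/2}(1+K)\xi\|^2},\qquad 0\ne\xi\in\ell^2,
\end{equation}
that is, the eigenvalues of $N^{1/2}(1-K)(1+K)^{-1}N^{1/2}$. The multiplicity of $\lambda>0$ is the real dimension of the space of solutions $\xi\in\ell^2$ of
\begin{equation}\label{eig}
(m-\lambda)\xi_m=(m+\lambda)(K\xi)_m\qquad(m\ge1).
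\end{equation}
\end{lemma}

\begin{proof}
For finitely supported $\xi$, let $g=\sum_m m^{-1/2}\xi_mF_m\circ f$ and $u=\Re g$. By \eqref{weld} and \eqref{faber},
$$
g(z(s))=\sum_{n\ge1}n^{-1/2}\big(\xi_ne^{ins}+(B\xi)_ne^{-ins}\big).
$$
Hence $u(z(s))=\Re\sum_n\eta_ne^{ins}$ with $\eta=N^{-1/2}(1+K)\xi$. By the Parseval and Stokes formulas,
$$
\int_{\partial\Omega}u^2ds=\pi\|\eta\|^2,\qquad
\int_\Omega|\nabla u|^2=\frac1{2i}\int_{\partial\Omega}\bar g\,dg=\pi\big(\|\xi\|^2-\|K\xi\|^2\big).
$$
Since $1+K$ is invertible, $\xi\mapsto u|_{\partial\Omega}$ extends to an isomorphism of $\ell^2$ onto the space of real $H^{1/2}$ functions with zero mean. Both formulas extend by continuity. Thus \eqref{ray} is the Steklov Rayleigh quotient. Its Euler--Lagrange equation is $(1-K)\xi=\lambda N^{-1}(1+K)\xi$, which is \eqref{eig}.
\end{proof}

The next lemma involves no smallness assumption. It is what allows us to treat an arbitrary competitor.

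\begin{lemma}\label{L23}
The welding coefficients satisfy
$$
|b_1|\le\frac{1-\lambda_1}{1+\lambda_1},\qquad
2k|b_k|^2\le\sum_{n\ge k}\log\frac{\lambda_{2n-1}\lambda_{2n}}{n^2}\quad(k\ge2).
$$
\end{lemma}

\begin{proof}
Take $\xi=(\xi_1,0,0,\dots)$ with $|\xi_1|=1$ and $\overline{b_1\xi_1}=|b_1|\xi_1$. Then \eqref{ray} gives $\lambda_1\le(1-|b_1|^2)/(1+|b_1|)^2$, which is the first inequality.

Let $P$ be the projection onto the subspace $\C^n$ of the first $n$ coordinates, and let $K_n=PKP$. All determinants and traces below are taken on $\C^n$ as a real space. On this subspace, the numerator of \eqref{ray} is the quadratic form of $1-K_n^2-T$, where $T=PK(1-P)KP\ge0$. The denominator is at least the form of $(1+K_n)N^{-1}(1+K_n)$. Since $K_n$ anticommutes with $i$, we have $\det(1+K_n)=\det(1-K_n)$, and so $\det(1+K_n)^2=\det(1-K_n^2)$. The min-max principle now gives
$$
\lambda_1\cdots\lambda_{2n}\le(n!)^2\,\frac{\det(1-K_n^2-T)}{\det(1-K_n^2)}=(n!)^2\det(1-T'),
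$$
where $T'=(1-K_n^2)^{-1/2}T(1-K_n^2)^{-1/2}$. Here $0\le T'<1$ and $\Tr\,T'\ge\Tr\,T$. Therefore
\begin{equation}\label{prod}
\lambda_1\cdots\lambda_{2n}\le(n!)^2e^{-\Tr\,T}=(n!)^2\exp\Big(-2\sum_{m\le n<l}|B_{ml}|^2\Big).
\end{equation}
The zeta-regularized determinant of $\Lambda_\Omega$ equals the perimeter \cite{EW,GG}, so it is the same for $\Omega$ and $\D$. In view of \eqref{asym}, this means that $\sum_{j\ge1}\log(\lambda_j/\lambda_j^0)=0$. Combine this identity with \eqref{prod} for $n=k-1$, keeping only the term $|B_{1k}|^2=k|b_k|^2$.
\end{proof}

\section{Eigenvalues of a nearly circular domain}

Let $R\ge1$. A complex sequence $\beta$ is called {\it $R$-bounded} if $|\beta_k|\le R^{k+1}$ for all $k$. Then $X_\beta$ is majorized by $R^2xy/((1-Rx)(1-Ry))$, which equals $1/4$ at $x=y=1/(3R)$. Consequently,
\begin{equation}\label{maj}
\begin{gathered}
\text{the coefficients of $x^my^n$ in $\log(1-X_\beta)$, $(1-X_\beta)^{-1}$, $(1-X_\beta)^{-2}$}\\
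\text{are at most $(3R)^{m+n}$ in absolute value.}
\end{gathered}
\end{equation}

In this section $\Omega$ has welding coefficients $b_k=r^{k+1}\beta_k$, with $\beta$ an $R$-bounded sequence. The constants $C$ depend only on $R$, and $r$ is small in terms of $R$. We write $c_{mn}=c_{mn}(\beta)$. By \eqref{gen},
$$
B_{mn}=\sqrt{mn}\,r^{m+n}c_{mn}.
$$

Fix $n\ge1$. A {\it path} is a finite, possibly empty, sequence $\m=(m_1,\dots,m_j)$ of positive integers different from $n$. Its {\it weight} is $d=m_1+\dots+m_j$. There are at most $2^d$ paths of weight $d$. Put
$$
S_m(\lambda)=\frac{m+\lambda}{m-\lambda},\qquad
W_\m(\lambda)=\prod_{i=1}^jm_iS_{m_i}(\lambda)r^{2m_i},\qquad
\Pi_\m=c_{nm_1}\overline{c_{m_1m_2}}\,c_{m_2m_3}\cdots .
$$
The product $\Pi_\m$ has $j+1$ factors. Every second factor is conjugated, and the last one has indices $m_j,n$. For the empty path, $W_\m=1$ and $\Pi_\m=c_{nn}$. On the interval $J_n=[n-\frac14,n+\frac14]$ define
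\begin{equation}\label{MG}
G_n=\sum_{j\ {\rm even}}W_\m\Pi_\m,\qquad M_n=\sum_{j\ {\rm odd}}W_\m\Pi_\m,\qquad
\tau_n=\frac1{nr^{2n}}\,\frac{n-\lambda}{n+\lambda}.
\end{equation}
For $m\ne n$ and complex $\lambda$ with $|\lambda-n|\le\frac12$ we have $|S_m|\le5m$. Using $5m^2\le5^m$ and the Cauchy estimate, we obtain
\begin{equation}\label{W}
|W_\m|\le(5r^2)^d,\qquad|\partial_\lambda W_\m|\le4(5r^2)^d\qquad\text{on }J_n .
\end{equation}
Also $|\Pi_\m|\le(3R)^{2n+2d}$ by \eqref{maj}. So the series \eqref{MG} converge, and
\begin{equation}\label{crude}
|M_n|\le Cr^2(3R)^{2n},\qquad|G_n-c_{nn}|\le Cr^4(3R)^{2n},\qquad|G_n|\le C(3R)^{2n}.
\end{equation}
Reversing a path with odd $j$ conjugates $\Pi_\m$. Hence $M_n$ is real.

\begin{lemma}\label{L31}
The eigenvalues $\lambda_{2n-1},\lambda_{2n}$ lie in $J_n$. They can be labelled $\lambda_n^+,\lambda_n^-$ so that
$$
\tau_n-M_n=\pm|G_n|\qquad\text{at }\lambda=\lambda_n^\pm .
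$$
\end{lemma}

\begin{proof}
By \eqref{maj}, $\|NKN\|\le Cr^2$. Since $(1-K)(1+K)^{-1}=1-2K+2K(1+K)^{-1}K$, Lemma \ref{L22} gives $|\lambda_k-\lambda_k^0|\le Cr^2$ for all $k$. So $\lambda_{2n-1}$ and $\lambda_{2n}$ are exactly the eigenvalues in $J_n$.

Let $\lambda\in J_n$, and let $S$ be the diagonal matrix with entries $S_m(\lambda)$ for $m\neq n$ and entry $0$ for $m=n$. Then $\|SK\|\le Cr^2<1$. The equations \eqref{eig} with $m\ne n$ say that $\xi=\xi_ne_n+SK\xi$, where $e_n$ is the $n$th coordinate vector. Equivalently, $\xi=\sum_{j\ge0}(SK)^j(\xi_ne_n)$. Substitute this into the equation with $m=n$ and take complex conjugates. The result is
$$
(\tau_n-M_n)\bar\xi_n=G_n\xi_n .
$$
Thus $\lambda$ is an eigenvalue exactly when $|\tau_n-M_n|=|G_n|$, and it is double when both sides vanish.

At the endpoints of $J_n$, the function $\tau_n$ has opposite signs and $|\tau_n|\ge(9n^2r^{2n})^{-1}$. By \eqref{crude}, this exceeds $|M_n|+|G_n|$. Hence each of the two functions $\tau_n-M_n\mp|G_n|$ has a zero in $J_n$. These zeros are either two distinct eigenvalues or one double eigenvalue.
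\end{proof}

\begin{lemma}\label{L32}
If $\Sp(\tilde\Omega)=\Sp(\Omega)$, then the welding coefficients of $\tilde\Omega$ have the form $r^{k+1}\tilde\beta_k$, where $\tilde\beta$ is $\tilde R$-bounded and $\tilde R$ depends only on $R$.
\end{lemma}

\begin{proof}
Let $t_n^\pm=(n-\lambda_n^\pm)/(n+\lambda_n^\pm)$. By Lemma \ref{L31} and \eqref{crude},
$$
|t_n^\pm|\le Cn(3Rr)^{2n}\le\tfrac12,\qquad|t_n^++t_n^-|\le Cnr^2(3Rr)^{2n}.
$$
In the second estimate the leading terms $\pm|c_{nn}|$ have cancelled. Therefore
$$
\Big|\log\frac{\lambda_n^+\lambda_n^-}{n^2}\Big|=2\big|{\rm artanh}\,t_n^++{\rm artanh}\,t_n^-\big|\le Cnr^2(3Rr)^{2n}.
$$
Lemma \ref{L23}, applied to $\tilde\Omega$, gives $|\tilde b_1|\le Cr^2$ and $|\tilde b_k|\le Cr(3Rr)^k$ for $k\ge2$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $\tilde\Omega$ be a smooth bounded domain with $\Sp(\tilde\Omega)=\Sp(\Omega)$. The Steklov spectrum of a smooth compact surface determines the number and the lengths of its boundary components \cite[Theorem 1.7]{GPPS}. So $\tilde\Omega$ is simply connected and has perimeter $2\pi$. By Lemma \ref{L32}, its welding coefficients are $r^{k+1}\tilde\beta_k$, and both $\beta$ and $\tilde\beta$ are $R$-bounded for some $R$ depending only on $A$. By Lemma \ref{L21}(a), we can choose the origin of arc length on $\partial\tilde\Omega$ so that
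\begin{equation}\label{norm}
\tilde\beta_1\ \text{is real},\qquad\tilde\beta_1\beta_1\ge0,\qquad\Re\tilde\beta_2\ge0 .
\end{equation}
By Lemma \ref{L21}(b), it suffices to prove that $h=\tilde\beta-\beta$ vanishes.

If $Q$ is a quantity computed from $\beta$, we write $\tilde Q$ for the same quantity computed from $\tilde\beta$, and put $\delta Q=\tilde Q-Q$. Since $\beta$ is real, $c_{mn}$, $\Pi_\m$ and $G_n$ are real. Let $\I$ be the set of odd positive integers in case (i), and the set of all positive integers in case (ii). In case (i), $X_\beta$ contains only monomials of even degree, so $c_{mn}=0$ for odd $m+n$.

Let $0<\theta\le1/(6R)$ be a parameter, to be chosen later. Put
$$
H=\sup_{k\ge1}\theta^{k+1}|h_k|,\qquad
E=H^2+\sup_{k\in\I}k^{-\alpha}\theta^{2k+2}|\Re h_k| .
$$
Both numbers are finite. In $E$, the real parts of the $h_k$ with $k\in\I$ count as quantities of second order. This reflects the tangency described in the Introduction. We shall prove that $E\le\frac12E$.

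From now on, $C$ denotes constants depending only on $\alpha$ and $A$, and $C_\theta$ denotes constants that may also depend on $\theta$. They may change from line to line. The number $r$ is small in terms of $\alpha$, $A$ and $\theta$.

\begin{lemma}\label{L41}
Let $m,n\ge1$ and $p=m+n$. Then
\begin{align}
|c_{mn}|&\le C^mn^{-\alpha},\label{c0}\\
|\delta c_{mn}-h_{p-1}|&\le C\theta^{2-p}H,\label{c1}\\
|\Re(\delta c_{mn}-h_{p-1})|&\le Cp^\alpha\theta^{2-2p}E\qquad\text{if }p-1\in\I.\label{c2}
\end{align}
In particular, $|\delta c_{mn}|\le C\theta^{-p}H$, and $|\Re\,\delta c_{mn}|\le Cp^\alpha\theta^{-2p}E$ if $p-1\in\I$.
\end{lemma}

\begin{proof}
For a series $g=\sum_{j\ge1}g_jy^j$ put $\|g\|=\sup_jj^\alpha|g_j|$. Since $\alpha>1$, we have $\|gg'\|\le C\|g\|\,\|g'\|$ for any two such series. Write $X_\beta=\sum_ix^iX_i(y)$, so that $\|X_i\|\le A$. The coefficient of $x^m$ in $-\log(1-X_\beta)$ is a sum of $2^{m-1}$ products of at most $m$ series $X_i$, with coefficients at most $1$. This proves \eqref{c0}.

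The sequences $\beta+\sigma h$, $0\le\sigma\le1$, are $R$-bounded. Taylor's formula gives
$$
\sum_{m,n}\delta c_{mn}x^my^n=\int_0^1\frac{X_h\,d\sigma}{1-X_{\beta+\sigma h}}
=\frac{X_h}{1-X_\beta}+\int_0^1\frac{(1-\sigma)X_h^2\,d\sigma}{(1-X_{\beta+\sigma h})^2}.
$$
By the first expression and \eqref{maj},
$$
|\delta c_{mn}-h_{p-1}|\le\sum_{i,j\ge1}(3R)^{i+j}\theta^{i+j-p}H\le C\theta^{2-p}H .
$$

For \eqref{c2} we use the second expression. The series $(1-X_\beta)^{-1}$ is real, and in case (i) it contains only monomials of even degree. So, if $p-1\in\I$, the coefficient of $x^my^n$ in $X_h/(1-X_\beta)$ is $h_{p-1}$ plus a real linear combination of the $h_k$ with $k\in\I$. The real part of this combination is bounded by
$$
\sum_{i,j\ge1}(3R)^{i+j}p^\alpha\theta^{2(i+j-p)}E\le Cp^\alpha\theta^{4-2p}E .
$$
The coefficient of $x^my^n$ in the remaining integral is at most $Cp^2\theta^{-p}H^2$. This is at most $C\theta^{2-2p}E$, because $p\ge2$.
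\end{proof}

\begin{lemma}\label{L42}
For every $n$ and every nonempty path $\m$ of weight $d$,
$$
|\delta\Pi_\m|\le C_\theta^d\,\theta^{-2n}H,\qquad|\Re\,\delta\Pi_\m|\le C_\theta^d\,\theta^{-2n}E .
$$
\end{lemma}

\begin{proof}
Write $\Pi_\m=x_0x_1\cdots x_j$, and let $p_i$ be the sum of the two indices of the factor $x_i$. Then $\sum_ip_i=2n+2d$ and $j\le d$. By \eqref{maj} and Lemma \ref{L41},
$$
|x_i|,\,|\tilde x_i|\le\theta^{-p_i},\qquad|\delta x_i|\le C\theta^{-p_i}H .
$$
Replacing the factors one at a time gives the first estimate. Doing this twice gives
$$
\Big|\delta\Pi_\m-\sum_{i=0}^j\delta x_i\prod_{l\ne i}x_l\Big|\le C(j+1)^2\theta^{-2n-2d}H^2 .
$$

It remains to bound $\Re\,\delta x_i\prod_{l\ne i}x_l$; recall that the $x_l$ are real. In case (i), this term vanishes unless $p_l$ is even for all $l\ne i$. Then $p_i$ is even as well, because $\sum_lp_l$ is even. So in both cases we may use the bound $|\Re\,\delta x_i|\le Cp_i^\alpha\theta^{-2p_i}E$.

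If $0<i<j$, then $p_i\le d$, and the term is at most $Cd^\alpha\theta^{-2n-3d}E$. If $i=0$, then $p_0\le n+d$, and $|x_j|\le C^dn^{-\alpha}$ by \eqref{c0}. The term is then at most
$$
C(n+d)^\alpha\theta^{-2n-2d}E\cdot\theta^{-2d}\cdot C^dn^{-\alpha}\le C_\theta^d\,\theta^{-2n}E .
$$
The case $i=j$ is symmetric.
\end{proof}

We separate the paths of weight at most one in \eqref{MG} by writing
\begin{equation}\label{split}
G_n=c_{nn}+G_n^*\quad(n\ge1),\qquad M_n=r^2S_1|\beta_n|^2+M_n^*\quad(n\ge2).
\end{equation}
The sums $G_n^*$ and $M_n^*$ involve only paths with $d\ge2$. By \eqref{W} and Lemma \ref{L42}, on $J_n$ we have
\begin{equation}\label{star}
|\delta Q|\le C_\theta r^4\theta^{-2n}H,\qquad|\Re\,\delta Q|\le C_\theta r^4\theta^{-2n}E\qquad(Q=G_n^*,M_n^*).
\end{equation}
Applying \eqref{c0} to the first and last factors of each $\Pi_\m$, we also obtain
\begin{equation}\label{Gstar}
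|G_n^*|\le Cr^4n^{-2\alpha}.
\end{equation}

The next lemma extracts what we need from the equality of the spectra.

\begin{lemma}\label{L43}
For every $n\ge1$, at the point $\lambda=\lambda_{2n}$,
$$
|\delta M_n|+\big|\delta(|G_n|^2)\big|\le C_\theta r^4E .
$$
\end{lemma}

\begin{proof}
We omit the index $n$ from $M$, $G$ and $\tau$. Say that a quantity $Q$ has {\it size} $s$ if it is real when computed from $\beta$ and
$$
|Q|,\,|\tilde Q|\le s,\qquad|\delta Q|\le sH,\qquad|\Re\,\delta Q|\le sE .
$$
If $Q_1$ and $Q_2$ have sizes $s_1$ and $s_2$, then $Q_1Q_2$ has size $3s_1s_2$. Indeed,
$$
\delta(Q_1Q_2)=Q_1\,\delta Q_2+Q_2\,\delta Q_1+\delta Q_1\,\delta Q_2=\tilde Q_1\,\delta Q_2+Q_2\,\delta Q_1 .
$$
By \eqref{W} and Lemmas \ref{L41} and \ref{L42}, on $J_n$ the quantities $M$ and $G$ have size $C_\theta^n$. Their derivatives in $\lambda$ have size $C_\theta^nr^2$, since the empty path does not contribute to them.

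The function $\tau$ is monotone on $J_n$. We use it as the independent variable and denote $d/d\tau$ by a dot. Since $d\lambda/d\tau=-\frac12(n+\lambda)^2r^{2n}$, the quantities $\dot M$ and $\dot G$ have size $C_\theta^nr^{2n+2}$. Let $J=[\lambda_{2n-1},\lambda_{2n}]$. By Lemma \ref{L31} and \eqref{crude}, $|\tau|\le C^n$ on $J$.

Put $\chi=(\tau-M)^2-|G|^2$. Lemma \ref{L31} applies to both domains, so both $\chi$ and $\tilde\chi$ vanish at the endpoints of $J$. If $J$ is a single point, they vanish there to second order. By Rolle's theorem, $\delta\dot\chi=0$ at some point of $J$. Since
$$
\tfrac12\dot\chi=\tau-M-(\tau-M)\dot M-\Re(\bar G\dot G),
$$
at that point we have
$$
|\delta M|=\big|\Re\,\delta\big((\tau-M)\dot M+\bar G\dot G\big)\big|\le C_\theta^nr^{2n+2}E .
$$
The function $\delta\dot M$ is real, so $|\delta\dot M|\le C_\theta^nr^{2n+2}E$. The variable $\tau$ changes by at most $2C^n$ on $J$. Hence $|\delta M|\le C_\theta^nr^{2n+2}E$ on all of $J$. At $\lambda=\lambda_{2n}$, the equality $\chi=\tilde\chi=0$ gives
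$$
\delta(|G|^2)=-(2\tau-M-\tilde M)\,\delta M ,
$$
so $\delta(|G|^2)$ satisfies a bound of the same form. Finally, $C_\theta^nr^{2n+2}\le C_\theta r^4$ for all $n\ge1$ as soon as $C_\theta r^2\le1$.
\end{proof}

\begin{lemma}\label{L44}
For all $k,n\ge1$,
\begin{align}
\big||\tilde\beta_k|^2-\beta_k^2\big|&\le C_\theta r^2\theta^{-2k}E,\label{mod}\\
\big||\tilde c_{nn}|^2-c_{nn}^2\big|&\le C_\theta r^2(1+|c_{nn}|)\,\theta^{-4n}E.\label{gap}
\end{align}
\end{lemma}

\begin{proof}
For $k\ge2$, estimate \eqref{mod} follows from Lemma \ref{L43}, \eqref{split} and \eqref{star}, because $|S_1|\ge1$ and $\delta M_k^*$ is real. Next,
$$
\delta(|G_n|^2)-\delta(|c_{nn}|^2)=2c_{nn}\Re\,\delta G_n^*+2G_n^*\,\Re\,\delta G_n+2\Re\big(\overline{\delta c_{nn}}\,\delta G_n^*\big)+|\delta G_n^*|^2 .
$$
By \eqref{star}, \eqref{Gstar} and Lemma \ref{L41}, the right-hand side is at most $C_\theta r^4(1+|c_{nn}|)\theta^{-4n}E$ in absolute value. With Lemma \ref{L43}, this gives \eqref{gap}. Since $c_{11}=\beta_1$, the case $n=1$ of \eqref{gap} gives the case $k=1$ of \eqref{mod}.
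\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} in case {\rm(i)}]
Put $\eta=\theta^2+C_\theta r^2$, with $C_\theta$ sufficiently large. We estimate each term in the definition of $E$ by $C\eta E$.

For even $k$ we have $\beta_k=0$, and \eqref{mod} gives $\theta^{2k+2}|h_k|^2\le\eta E$.

For $k=1$, note that $\frac12\beta_1^2=c_{22}-\beta_3\ge2^{-\alpha}A^{-1}$. By \eqref{norm}, $h_1$ is real and $|\tilde\beta_1^2-\beta_1^2|=|h_1|(|\tilde\beta_1|+|\beta_1|)$. So \eqref{mod} gives $|h_1|+|h_1|^2\le C\eta E$.

Now let $k=2n-1\ge3$. Put
$$
x=k^{-\alpha}\theta^{4n}\Re h_k,\qquad y=\theta^{4n}|h_k|^2,\qquad u=k^\alpha\beta_k,\qquad v=k^\alpha c_{nn}.
$$
Since $|\tilde\beta_k|^2-\beta_k^2=2\beta_k\Re h_k+|h_k|^2$, estimate \eqref{mod} gives
\begin{equation}\label{e1}
|2ux+y|\le\eta E .
\end{equation}
Similarly, $|\tilde c_{nn}|^2-c_{nn}^2=2c_{nn}\Re\,\delta c_{nn}+|\delta c_{nn}|^2$. By \eqref{c1} and \eqref{c2},
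$$
\big||\delta c_{nn}|^2-|h_k|^2\big|\le C\theta^{2-4n}E,\qquad
|c_{nn}\Re(\delta c_{nn}-h_k)|\le C|v|\theta^{2-4n}E .
$$
Hence \eqref{gap} gives
\begin{equation}\label{e2}
|2vx+y|\le C(1+|v|)\eta E .
\end{equation}
By hypothesis, $|u|\le A$ and $|v-u|\ge A^{-1}$, so $1+|v|\le C|v-u|$. Subtracting \eqref{e1} from \eqref{e2} gives $|x|\le C\eta E$. Then \eqref{e1} gives $y\le C\eta E$.

Taking suprema, we obtain $E\le C(\theta^2+C_\theta r^2)E$, where $C$ does not depend on $\theta$. Choose first $\theta$ and then $r_0$ so that the factor in front of $E$ is at most $1/2$. Then $E=0$, and therefore $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} in case {\rm(ii)}]
Fix $\theta=1/(6R)$, so that $C_\theta$ and $C$ have the same meaning. Write $\tilde\beta_k=|\tilde\beta_k|e^{i\phi_k}$, with $\phi_k=0$ if $\tilde\beta_k=0$. By \eqref{norm}, $e^{i\phi_1}=1$ and $\cos\phi_2\ge0$. Put $\beta_k^*=\beta_ke^{i\phi_k}$. From \eqref{mod} and $\beta_k\ge A^{-1}k^{-\alpha}$,
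\begin{equation}\label{rad}
|\tilde\beta_k-\beta_k^*|\le Cr^2k^\alpha\theta^{-2k}E,\qquad|\tilde\beta_k-\beta_k^*|^2\le Cr^2\theta^{-2k}E .
\end{equation}
The sequence $\beta^*$ is $R$-bounded. Arguing as in the proof of \eqref{c1}, we deduce from the first inequality that $|\tilde c_{nn}-c_{nn}(\beta^*)|\le Cr^2n^\alpha\theta^{-4n}E$. Since $c_{nn}\ge\beta_{2n-1}\ge C^{-1}n^{-\alpha}$, estimate \eqref{gap} gives the same bound for $\big||\tilde c_{nn}|-c_{nn}\big|$. Thus
\begin{equation}\label{def}
c_{nn}(\beta)-|c_{nn}(\beta^*)|\le Cr^2n^\alpha\theta^{-4n}E .
\end{equation}

Let $q_\mu\ge0$ be the values at $\beta$ of the terms of the polynomial $c_{nn}$, and let $q_\mu e^{i\Phi_\mu}$ be their values at $\beta^*$. Write $c_{nn}(\beta^*)=|c_{nn}(\beta^*)|e^{i\Phi}$. The left-hand side of \eqref{def} equals
$$
\frac12\sum_\mu q_\mu|e^{i\Phi_\mu}-e^{i\Phi}|^2 .
$$
By \eqref{gen}, $c_{nn}$ contains the monomials $\beta_{2n-1}$, $\beta_1\beta_{2n-3}$ (for $n\ge2$) and $\beta_2\beta_{2n-4}$ (for $n\ge3$), with coefficients at least $1/2$. For each of them $q_\mu\ge C^{-1}n^{-\alpha}$. Therefore
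\begin{align*}
|e^{i\phi_{2n-1}}-e^{i\phi_{2n-3}}|&\le Cr\,n^\alpha\theta^{-2n}\sqrt E\qquad(n\ge2),\\
|e^{i\phi_{2n-1}}-e^{i(\phi_2+\phi_{2n-4})}|&\le Cr\,n^\alpha\theta^{-2n}\sqrt E\qquad(n\ge3).
\end{align*}
Summing the first inequality over $n$ proves
$$
|e^{i\phi_k}-1|\le Cr\,k^\alpha\theta^{-k}\sqrt E
$$
for odd $k$. The second inequality with $n=3$ then proves this for $k=2$, because $|e^{i\phi_2}-1|\le|e^{2i\phi_2}-1|$ when $\cos\phi_2\ge0$. The second inequality with $n>3$ proves it for the remaining even $k$.

Together with \eqref{rad}, this gives $|h_k|^2\le Cr^2\theta^{-2k}E$. By \eqref{mod}, $\beta_k|\Re h_k|$ satisfies the same bound. Hence $E\le Cr^2E$, and $h=0$ for small $r$.
\end{proof}

\section{The uniqueness theorem for ellipses}

Every non-circular ellipse is similar to a domain $\Omega_\e$ bounded by the curve
$$
z=w+\e/w,\qquad|w|=1,
$$
where $0<\e<1$. The eccentricity tends to zero with $\e$. Being spectrally determined is invariant under dilations. We let $s$ be arc length on $\partial\Omega_\e$, measured from the vertex $w=1$ and rescaled to total length $2\pi$. Let $f$, $\psi$ and $b_k$ be defined by \eqref{weld}, with $f$ defined on $\Omega_\e$. The $b_k$ are the welding coefficients of the similar ellipse of perimeter $2\pi$.

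By uniqueness of the welding, $f$ and $\psi$ are odd and commute with complex conjugation. In particular, the $b_k$ are real and vanish for even $k$.

\begin{lemma}\label{L51}
There is an absolute constant $A_0$ such that, for every sufficiently small $\e$, one can find $0<r\le A_0\sqrt\e$ with
$$
A_0^{-1}k^{-7/3}\le r^{-k-1}b_k\le A_0k^{-7/3}\qquad\text{for all odd }k.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
The case of a disk is known \cite{We,GPPS}. For $\Omega_\e$, put $\beta_k=r^{-k-1}b_k$ with $r$ from Lemma \ref{L51}. All the $\beta_k$ are non-negative. Keeping only the first two terms of the logarithm in \eqref{gen}, we get
$$
c_{nn}(\beta)-\beta_{2n-1}\ge\tfrac12\beta_1\beta_{2n-3}\ge\tfrac12A_0^{-2}(2n)^{-7/3}\qquad(n\ge2).
$$
So condition (i) of Theorem \ref{T2} holds with $\alpha=7/3$ and a constant $A$ independent of $\e$. Since $r\to0$ as $\e\to0$, the theorem applies for all small $\e$.
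\end{proof}

It remains to prove Lemma \ref{L51}. For $0\le\phi\le\pi/2$ put
$$
v_0(\phi)=i\int_0^\phi\sqrt{1-e^{-2i\sigma}}\,d\sigma=\int_0^\phi\sqrt{2\sin\sigma}\;e^{i(3\pi/4-\sigma/2)}d\sigma ,
$$
where we use the principal square root. For $0<\phi\le\pi/2$ and an absolute constant $c>0$,
\begin{equation}\label{v0}
\Re v_0(\phi)\le-c\,\phi^{3/2},\qquad\Im v_0(\phi)>0 .
\end{equation}

\begin{lemma}\label{L52}
There is a constant $C$ such that the integrals
$$
T_k=\int_0^{\pi/2}\Im\,e^{kv_0(\phi)}\sin\phi\,d\phi
$$
satisfy $C^{-1}\le k^{4/3}T_k\le C$ for all odd $k\ge1$.
\end{lemma}

\begin{proof}
As $\phi\to0$, we have $v_0(\phi)\sim-\gamma\phi^{3/2}$ with $\gamma=\frac{2\sqrt2}3e^{-i\pi/4}$. Substitute $\phi=k^{-2/3}x$. By \eqref{v0} and dominated convergence,
$$
\lim_{k\to\infty}k^{4/3}T_k=\Im\int_0^\infty e^{-\gamma x^{3/2}}x\,dx=\tfrac23\,\Gamma(\tfrac43)\,|\gamma|^{-4/3}\sin\tfrac\pi3>0 .
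$$
It is therefore enough to prove that $T_k>0$ for each odd $k$.

On the quadrant $\{\Re w>0,\ \Im w>0\}$ consider
$$
v(w)=\int_1^w\sqrt{1-\omega^{-2}}\,\frac{d\omega}\omega ,
$$
so that $v(e^{i\phi})=v_0(\phi)$. In the variable $\xi=w^2$, this is the Schwarz--Christoffel integral $\frac12\int\xi^{-3/2}(\xi-1)^{1/2}d\xi$. It maps the quadrant conformally onto
$$
\{\Im v<\pi/2\}\setminus\{\Re v\ge0,\ \Im v\le0\}.
$$
The interval $(1,\infty)$ goes to the positive real half-axis, and $(0,1)$ goes to the negative imaginary half-axis. The positive imaginary half-axis goes to the line $\Im v=\pi/2$. Also $v=-i/w+O(1)$ as $w\to0$.

Consequently $z=w+1/w$ is a holomorphic function of $v$ in the strip $0<\Im v<\pi/2$. It is continuous on the closed strip, and $z=O(|v|)$ as $\Re v\to-\infty$.

On the arc $w=e^{i\phi}$ we have $dz=-2\sin\phi\,d\phi$. Integrating by parts,
$$
T_k=-\frac12\Im\int e^{kv}dz=\frac k2\,\Im\int ze^{kv}dv ,
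$$
since the boundary terms are real. The last integral runs inside the strip from $0$ to the point $v(i)$ of the line $\Im v=\pi/2$. Replace this contour by the real half-axis from $0$ to $-\infty$, followed by the line $\Im v=\pi/2$ from $-\infty$ to $v(i)$. On that line both $z$ and $e^{kv}$ are purely imaginary, as $k$ is odd. So the line contributes nothing to the imaginary part, and
$$
T_k=-\frac k2\int_{-\infty}^0e^{kv}\,\Im z(v)\,dv .
$$
The preimage of the negative real half-axis is a curve in the open quadrant that tends to $w=0$. By \eqref{v0}, it does not meet the unit circle. Hence $|w|<1$ on this curve, and $\Im z=(1-|w|^{-2})\Im w<0$ there. Thus $T_k>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L51}]
Write $e^{is}=Z(w)$ on $|w|=1$. Then $Z(1)=1$ and
$$
\frac{wZ'(w)}{Z(w)}=\kappa\sqrt{1-\e w^2}\,\sqrt{1-\e w^{-2}},
$$
where the normalizing constant satisfies $\kappa=1+O(\e^2)$. Thus $Z$ extends holomorphically to $\sqrt\e<|w|<1/\sqrt\e$ and continuously to the circle $|w|=\sqrt\e$. It is odd and commutes with conjugation. Put $r=Z(\sqrt\e)$. Then
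\begin{equation}\label{r}
\log r=-\kappa\int_{\sqrt\e}^1\sqrt{(1-\e x^2)(1-\e x^{-2})}\,\frac{dx}x=\log\sqrt\e+O(1).
\end{equation}
For $0\le\phi\le\pi/2$ we have $Z(\sqrt\e\,e^{i\phi})=re^{v_\e(\phi)}$, where
\begin{equation}\label{ve}
v_\e(\phi)=i\kappa\int_0^\phi\sqrt{1-\e^2e^{2i\sigma}}\,\sqrt{1-e^{-2i\sigma}}\,d\sigma=v_0(\phi)+O(\e^2\phi^{3/2}).
\end{equation}

Next we show that
\begin{equation}\label{fp}
f'=1+o(1)\quad\text{uniformly on }[-2\sqrt\e,2\sqrt\e]\text{ as }\e\to0 .
\end{equation}
The complement of the image of a univalent function $\zeta+O(1/\zeta)$ on $\{|\zeta|>1\}$ lies in the closed disk of radius $2$ about the origin \cite[Chapter 1]{Po}. So $|f|\le2$, and $f'$ and $f''$ are bounded on $\{|z|\le3/4\}$ uniformly for small $\e$. Since the coefficient of $\zeta$ in $\psi$ is $1$, Cauchy's theorem gives
$$
1=\frac1{2\pi i}\oint_{|w|=1/2}f(w+\e/w)\,\frac{Z'(w)}{Z(w)^2}\,dw .
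$$
On this circle $Z(w)\to w$ and $Z'(w)\to1$ uniformly as $\e\to0$. Hence $f'(0)=1+o(1)$, and \eqref{fp} follows.

Integration by parts gives
$$
b_k=-\frac1{2\pi ik}\oint_{|\zeta|=1}\zeta^k\,d\psi=-\frac1{2\pi ik}\oint_{|w|=1}Z(w)^kf'(w+\e/w)\,d(w+\e/w).
$$
The map $w\mapsto w+\e/w$ sends the annulus $\sqrt\e\le|w|\le1$ into $\overline{\Omega_\e}$. So we may move the contour to the circle $w=\sqrt\e\,e^{i\phi}$, on which $w+\e/w=2\sqrt\e\cos\phi$. Using the symmetries of $Z$ and $f$, we obtain for odd $k$
$$
r^{-k-1}b_k=\frac{4\sqrt\e}{\pi rk}\int_0^{\pi/2}\Im\,e^{kv_\e(\phi)}\,f'(2\sqrt\e\cos\phi)\sin\phi\,d\phi .
$$
By \eqref{v0}, \eqref{ve} and \eqref{fp}, this integral differs from $T_k$ by at most
$$
\int_0^\infty\big(o(1)+C\e^2k\phi^{3/2}\big)e^{-ck\phi^{3/2}/2}\,\phi\,d\phi=o(1)\,k^{-4/3},
$$
where $o(1)\to0$ as $\e\to0$ uniformly in $k$. The lemma now follows from Lemma \ref{L52} and \eqref{r}.
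\end{proof}

\appendix
\section{Proofs of Lemma \ref{L21}(c) and Proposition \ref{P3}}

\begin{proof}[Proof of Lemma \ref{L21}{\rm(c)}]
For small $\rho$, the function $\psi(\zeta)=\zeta+\sum_kb_k\zeta^{-k}$ is univalent on $\{|\zeta|>1/2\}$. The curve $\Gamma=\psi(\S)$ is analytic and tends to $\S$ in $C^\infty$ as $\rho\to0$. Let $v$ be holomorphic inside $\Gamma$, with $\Im v(0)=0$ and $\Re v(\psi(\zeta))=-\log|\psi'(\zeta)|$ for $\zeta\in\S$. Put $g(z)=\int_0^ze^{v(\omega)}d\omega$.

The function $g$ extends holomorphically across $\Gamma$. By the Schauder estimates, it is $C^2$-close to the identity for small $\rho$. So $g$ is univalent, and $z(s)=g(\psi(e^{is}))$ is a strictly convex analytic curve. It has unit speed by the choice of $v$. The domain bounded by this curve satisfies \eqref{weld} with $f=g^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
For a series $X=\sum X_{ij}x^iy^j$ without constant term, put $\|X\|_1=\sum|X_{ij}|$ and $\|X\|_\alpha=\sup(i+j)^\alpha|X_{ij}|$. In a product of $l$ monomials, some factor carries at least the fraction $1/l$ of the total degree. Therefore
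$$
\|X_1\cdots X_l\|_\alpha\le l^\alpha\sum_{i=1}^l\|X_i\|_\alpha\prod_{j\ne i}\|X_j\|_1 .
$$
Since $\alpha>2$, the map $\beta\mapsto X_\beta$ is continuous on $U$ in both norms, and $\|X_\beta\|_1=\sum_kk|\beta_k|<1$. So the series $\sum_lX_\beta^l/l$ converges in $\|\cdot\|_\alpha$, locally uniformly on $U$. Put $p_n=c_{nn}(\beta)-\beta_{2n-1}$. It follows that $\beta\mapsto(n^\alpha p_n)_{n\ge2}$ is a continuous map from $U$ to $\ell^\infty$. This proves openness and the local uniformity of $A$.

To prove density, we may assume that $\beta_1\ne0$. Then $p_2=\frac12\beta_1^2\ne0$. For $n\ge3$, \eqref{gen} shows that $p_n-\beta_1\beta_{2n-3}$ depends only on $\beta_1,\dots,\beta_{2n-4}$. Given $\e>0$, change $\beta_{2n-3}$ by $\pm\e n^{-\alpha}$ successively for $n=3,4,\dots$, choosing each sign so that $|p_n|\ge|\beta_1|\e n^{-\alpha}$. The new sequence satisfies (i) with some $A$. Its distance from $\beta$ is at most $2^\alpha\e$, and it belongs to $U$ for small $\e$.
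\end{proof}

\end{document}
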